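\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Km}{\operatorname{Km}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{question}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{setup}[subsection]{Setup}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{section}

\title[Oka complements of balls]{Oka complements of balls in complex tori and K3 surfaces}
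\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a small closed ball in a complex torus of dimension at least two is an Oka manifold. More generally, one may remove any polynomially convex compact subset of an open fundamental parallelepiped. The resulting bound on the radius is sharp: for certain two-dimensional tori, the complement of an embedded ball is Oka below this radius and Kobayashi hyperbolic above it. We deduce that the complement of a small ball about a general point is Oka for a set of K3 surfaces whose periods are dense.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex manifold $Y$ is \emph{Oka} if holomorphic maps to $Y$ from neighborhoods of compact convex sets in $\C^m$ can be approximated by entire maps $\C^m\to Y$. By a theorem of Forstneri\v{c} \cite{F06}, this is equivalent to the Oka principle with approximation for maps from all Stein manifolds to $Y$. It is a basic problem to decide which closed sets can be removed from an Oka manifold without losing this property. Kusakabe \cite{Ku24} showed that one may remove any polynomially convex compact set from $\C^n$ for $n\geq 2$, and proved the analogous statement for Stein manifolds with the density property.

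Much less has been known for a compact complex torus $T=\C^n/\Lambda$ with $n\geq 2$. Complements of finite sets are Oka, see \cite[\S 5.6]{F17}. For $n=2$, Buzzard and Lu \cite[\S 4]{BuL} proved that the complement of a sufficiently small ball is dominable by $\C^2$. The Oka property asks for much more, including dominability at points arbitrarily close to the ball. To our knowledge it had not been established for the complement of any proper compact subset of a torus with nonempty interior. The difficulty is that the preimage of such a set in $\C^n$ accumulates at every point of the hyperplane at infinity, so the criteria for unbounded sets in \cite{Ku24,FW} do not apply directly. Our main result settles the problem for small balls in every torus.

\begin{theorem}[See Theorem \ref{theorem torus} and Corollary \ref{corollary radius}]\label{intro torus}
Let $T=\C^n/\Lambda$ be a complex torus with $n\geq 2$. If $K$ is a polynomially convex compact subset of an open fundamental parallelepiped of $\Lambda$, then $T\setminus K$ is Oka. In particular, if $\lambda$ is the length of a shortest nonzero vector of $\Lambda$, then the complement of a closed ball of radius less than $\lambda/(4n^2)$ is Oka.
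\end{theorem}

No projectivity is assumed, and $K$ may occupy all but an arbitrarily small part of the volume of $T$. Since a connected Oka manifold of dimension $n$ is a holomorphic image of $\C^n$ by \cite{F17b}, there is a holomorphic map $\C^n\to T$ which omits the closed ball and nothing else.

It is not enough to assume that the ball is embedded. The condition in Theorem \ref{intro torus} can mark exactly the point where flexibility gives way to hyperbolicity.

\begin{theorem}[See Theorem \ref{theorem sharp}]\label{intro sharp}
There are flat K\"ahler tori $T$ of dimension two in which the closed ball $B_r$ of radius $r$ is embedded for $r<1/\sqrt2$, and for which
\begin{enumerate}
\item $T\setminus B_r$ is Oka if $r<1/2$;
\item $T\setminus B_r$ is Kobayashi hyperbolic if $1/2<r<1/\sqrt2$.
\end{enumerate}
\end{theorem}

We next consider K3 surfaces. Forstneri\v{c} and L\'arusson \cite{FL} showed that Kummer surfaces are stratified Oka. Recently Xie and Zhao \cite{XZ} proved that the periods of Oka K3 surfaces are dense. We show that density persists when a ball is removed.

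\begin{theorem}[See Theorem \ref{theorem K3} and Proposition \ref{proposition dense}]\label{intro K3}
Let $X$ be the Kummer surface of the Jacobian of a smooth genus two curve, and assume this Jacobian is isogenous to the square of an elliptic curve. Then for every point $p$ outside a finite union of curves in $X$, the complement of a sufficiently small closed coordinate ball about $p$ is Oka. The periods of these surfaces are dense in the period domain of K3 surfaces.
\end{theorem}

We do not prove the corresponding statement for every K3 surface; see Question \ref{question K3}.

The proof of Theorem \ref{intro torus} is short. The real hyperplanes spanned by the faces of the parallelepiped and of its translates have a neighborhood which misses $K+\Lambda$. Kusakabe's theorem gives an entire map which avoids the finitely many translates of $K$ in a large box. On a given compact part of the source, we then compose with a map which sends every point either into the neighborhood of the hyperplanes or to a nearby point of the box. The use of the gaps between lattice hyperplanes, together with approximation in one variable, goes back to Buzzard--Lu \cite{BuL}. The elementary automorphisms we compose are the overshears of Rosay--Rudin \cite{RR}.

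\subsection*{Outline}
Section \ref{sec prelim} states the results from Oka theory that we use. Section \ref{sec walls} contains the main argument, which needs no periodicity. In Section \ref{sec tori} we apply it to tori and prove sharpness. In Section \ref{sec K3} we cover a K3 surface by the complements of three Kummer configurations, and obtain density from the classification of monodromy orbit closures.

\subsection*{Notation and Conventions}
Throughout, $n\geq 2$. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and real scalar product on $\C^n$. An \emph{open fundamental parallelepiped} of a lattice $\Lambda\subset\C^n$ is a set $\{a+\sum t_i\lambda_i\mid 0<t_i<1\}$, where $a\in\C^n$ and $\lambda_1,\dots,\lambda_{2n}$ is a basis of $\Lambda$. Its subsets are identified with their images in $\C^n/\Lambda$. A subset of a complex manifold is \emph{Zariski open} if its complement is a closed analytic subset. The empty set counts as polynomially convex.

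\section{Oka manifolds and polynomial convexity}\label{sec prelim}

The results in this section are known. We take the convex approximation property of \cite{F06} as our definition.

\begin{definition}\label{definition oka}
A complex manifold $Y$ is \emph{Oka} if for every $m$ and every compact convex set $Q\subset\C^m$, each holomorphic map from a neighborhood of $Q$ to $Y$ is a uniform limit on $Q$ of holomorphic maps $\C^m\to Y$.
\end{definition}

\begin{theorem}\label{theorem known}
The following hold.
\begin{enumerate}
\item\label{item complement} \textup{(Kusakabe \cite{Ku24})} If $K\subset\C^n$ is compact and polynomially convex and $n\geq 2$, then $\C^n\setminus K$ is Oka.
\item\label{item local} \textup{(Kusakabe \cite{Ku21})} A complex manifold which is covered by Zariski open Oka subsets is Oka.
\item\label{item cover} \textup{(\cite[\S 5.6]{F17})} If $Y'\to Y$ is an unramified holomorphic covering, then $Y$ is Oka if and only if $Y'$ is.
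\end{enumerate}
\end{theorem}

We also need the simplest form of Kallin's separation lemma.

\begin{lemma}[Kallin \cite{Ka}]\label{lemma kallin}
Let $K_1,K_2\subset\C^n$ be polynomially convex compact sets. If there is a polynomial $p$ such that $p(K_1)$ and $p(K_2)$ have disjoint polynomial hulls in $\C$, then $K_1\cup K_2$ is polynomially convex.
\end{lemma}

\section{Closed sets separated by walls}\label{sec walls}

In this section we prove an Oka criterion for complements of closed sets in $\C^n$ which may be unbounded in all directions.

\begin{setup}\label{setup walls}
Let $\ell_1,\dots,\ell_N:\C^n\to\C$ be nonconstant complex affine functions and put $x_i=\Re\ell_i$. We assume that $(x_1,\dots,x_N):\C^n\to\R^N$ is injective. For $s>0$ we define the thickened walls and the box
\begin{align*}
W(s)&=\{z\in\C^n\mid \dist(x_i(z),\Z)<s\text{ for some }i\},\\
\Delta(s)&=\{z\in\C^n\mid |x_i(z)|\leq s\text{ for all }i\}.
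\end{align*}
The boxes are compact and exhaust $\C^n$. Fix $0<\delta<1/2$ and a closed set $E\subset\C^n$ with $E\cap W(\delta)=\emptyset$. Then $E$ is the disjoint union of the compact sets
\[
E_k=\{z\in E\mid k_i<x_i(z)<k_i+1\text{ for all }i\},\qquad k\in\Z^N.
\]
We assume that each $E_k$ is polynomially convex.
\end{setup}

\begin{lemma}\label{lemma box}
For every integer $R\geq 1$, the set $E\cap\Delta(R)$ is polynomially convex.
\end{lemma}

\begin{proof}
This set is a finite union of sets $E_k$. We show by induction on the size of a finite set $I\subset\Z^N$ that $\bigcup_{k\in I}E_k$ is polynomially convex. If $I$ has at least two elements, there are an index $i$ and an integer $a$ such that $\{k\in I\mid k_i<a\}$ and $\{k\in I\mid k_i\geq a\}$ are both nonempty. The two corresponding unions are polynomially convex by induction. The function $\ell_i$ maps them into the half planes $\{\Re w\leq a-\delta\}$ and $\{\Re w\geq a+\delta\}$, so Lemma \ref{lemma kallin} applies.
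\end{proof}

We first treat a single pair of opposite faces of the box.

\begin{lemma}\label{lemma one step}
Let $R\geq1$ be an integer, $M\subset\C^n$ a compact set, $\eta>0$, and $1\leq i\leq N$. There is a holomorphic automorphism $\psi$ of $\C^n$ such that for all $z\in M$:
\begin{enumerate}
\item[(a)] if $|x_i(z)|\leq R-\delta/2$, then $|\psi(z)-z|<\eta$;
\item[(b)] if $|x_i(z)|>R-\delta/2$, then $\psi(z)\in W(\delta/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The linear forms $d\ell_1,\dots,d\ell_N$ have no common kernel. As $n\geq 2$, some $d\ell_j$ is not a complex multiple of $d\ell_i$. Choose $v\in\C^n$ with $d\ell_i(v)=0$ and $d\ell_j(v)=1$. For a polynomial $g$ in one variable put
\[
\psi(z)=z+\bigl(e^{g(\ell_i(z))}-1\bigr)\,\ell_j(z)\,v.
\]
Then
\begin{equation}\label{eq overshear}
\ell_i\circ\psi=\ell_i,\qquad \ell_j\circ\psi=e^{g\circ\ell_i}\,\ell_j,
\end{equation}
and replacing $g$ by $-g$ gives the inverse of $\psi$.

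Choose $C>R$ such that $|\ell_i|\leq C$ and $|\ell_j|\leq C$ on $M$, and consider
\begin{align*}
S_0&=\{w\in\C\mid |\Re w|\leq R-\delta/2,\ |\Im w|\leq C\},\\
S_1&=\{w\in\C\mid R-\delta/4\leq|\Re w|\leq C,\ |\Im w|\leq C\}.
\end{align*}
The set $S_0\cup S_1$ consists of three disjoint closed rectangles, so it has connected complement. By Runge's theorem, we can take $g$ close to $0$ on $S_0$ and close to a large negative constant on $S_1$. We may thus arrange that
\[
C\,|v|\,|e^g-1|<\eta\ \text{ on }S_0,\qquad C\,|e^g|<\delta/2\ \text{ on }S_1.
\]
The first inequality gives (a).

For (b), suppose first that $R-\delta/2<|x_i(z)|<R-\delta/4$. By \eqref{eq overshear}, $x_i(\psi(z))=x_i(z)$, and this number is at distance less than $\delta/2$ from $R$ or $-R$. If instead $|x_i(z)|\geq R-\delta/4$, then $\ell_i(z)\in S_1$, and \eqref{eq overshear} gives $|x_j(\psi(z))|<\delta/2$. In both cases $\psi(z)\in W(\delta/2)$.
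\end{proof}

Note that there is no estimate for $g$ between the rectangles. None is needed, because the corresponding points only move along a wall. This is what allows the lemma to be iterated.

\begin{proposition}\label{proposition squeeze}
Let $R\geq 1$ be an integer, $L\subset\C^n$ a compact set, and $\varepsilon>0$. There is a holomorphic automorphism $\varphi$ of $\C^n$ such that every $z\in L$ satisfies at least one of the following:
\begin{enumerate}
\item $\varphi(z)\in W(\delta)$;
\item $\varphi(z)\in\Delta(R)$ and $|\varphi(z)-z|<\varepsilon$.
\end{enumerate}
Moreover, \textup{(2)} holds for every $z\in L\cap\Delta(R-\delta)$.
\end{proposition}

\begin{proof}
Let $c$ be a common Lipschitz constant of $x_1,\dots,x_N$, and choose $\eta>0$ with
\[
N\eta<\varepsilon,\qquad cN\eta<\delta/2.
\]
Put $M_0=L$. For $i=1,\dots,N$, let $\psi_i$ be the automorphism given by Lemma \ref{lemma one step} for the index $i$ and the compact set $M_{i-1}$, and put $M_i=\psi_i(M_{i-1})$. We set $\varphi=\psi_N\circ\dots\circ\psi_1$.

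Given $z\in L$, write $z_0=z$ and $z_i=\psi_i(z_{i-1})$. Call the $i$th step \emph{small} if $|x_i(z_{i-1})|\leq R-\delta/2$. A small step moves the point by less than $\eta$.

Suppose some step is not small, and let $i$ be the last such step. Then $z_i\in W(\delta/2)$. The later steps change each of the functions $x_j$ by less than $\delta/2$ in total. Hence $z_N\in W(\delta)$, which is (1).

Suppose all steps are small. Then $|z_N-z|<\varepsilon$, and for every $i$ we have
\[
|x_i(z_N)|\leq |x_i(z_{i-1})|+cN\eta<R.
\]
This is (2).

Finally, let $z\in L\cap\Delta(R-\delta)$. If the first $i-1$ steps are small, then $|x_i(z_{i-1})|\leq R-\delta+cN\eta<R-\delta/2$. By induction all steps are small.
\end{proof}

\begin{corollary}\label{corollary step}
Let $Q\subset Q'\subset\C^m$ be compact sets with $Q$ convex, and let $f$ be a holomorphic map from a neighborhood of $Q$ to $\C^n$ with $f(Q)\cap E=\emptyset$. For every $\varepsilon>0$ there is a holomorphic map $f':\C^m\to\C^n$ such that $|f'-f|<\varepsilon$ on $Q$ and $f'(Q')\cap E=\emptyset$.
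\end{corollary}

\begin{proof}
Choose an integer $R\geq2$ with $f(Q)\subset\Delta(R-1)$ and put $K=E\cap\Delta(R)$. By Lemma \ref{lemma box} and Theorem \ref{theorem known}\eqref{item complement}, $\C^n\setminus K$ is Oka. So there is a holomorphic map $h:\C^m\to\C^n\setminus K$ with $|h-f|<\varepsilon/2$ on $Q$ and $h(Q)\subset\Delta(R-\delta)$.

The compact set $L=h(Q')$ is disjoint from $K$. Choose $0<\varepsilon'<\varepsilon/2$ smaller than $\dist(L,K)$, and let $\varphi$ be given by Proposition \ref{proposition squeeze} for $R$, $L$ and $\varepsilon'$. Put $f'=\varphi\circ h$. By the last assertion of the proposition, $|f'-h|<\varepsilon'$ on $Q$, so $|f'-f|<\varepsilon$ there.

It remains to check that $\varphi(z)\notin E$ for $z\in L$. In case (1) this holds because $W(\delta)$ misses $E$. In case (2), the point $\varphi(z)$ lies in $\Delta(R)$, and it is not in $K$ by the choice of $\varepsilon'$.
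\end{proof}

\begin{theorem}\label{theorem walls}
In Setup \ref{setup walls}, the manifold $\C^n\setminus E$ is Oka.
\end{theorem}

\begin{proof}
Let $f_0$ be a holomorphic map from a neighborhood of a compact convex set $Q_0\subset\C^m$ to $\C^n\setminus E$, and let $\varepsilon>0$. Choose closed balls $Q_1\subset Q_2\subset\cdots$ which contain $Q_0$ and whose interiors exhaust $\C^m$. Using Corollary \ref{corollary step}, we inductively find holomorphic maps $f_{j+1}:\C^m\to\C^n$ for $j\geq0$ such that $f_{j+1}(Q_{j+1})\cap E=\emptyset$ and
\[
|f_{j+1}-f_j|<2^{-j-2}\min\{\varepsilon,d_0,\dots,d_j\}\quad\text{on }Q_j,
\]
where $d_j=\dist(f_j(Q_j),E)>0$. The sequence converges locally uniformly to a holomorphic map $f:\C^m\to\C^n$. On $Q_j$ we have $|f-f_j|\leq\frac12\min\{\varepsilon,d_j\}$. Thus $f(Q_j)$ misses $E$ for every $j$, and $|f-f_0|<\varepsilon$ on $Q_0$.
\end{proof}

\section{Complex tori}\label{sec tori}

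We now specialize to periodic sets. Throughout this section $T=\C^n/\Lambda$ is a compact complex torus with its flat metric, and
\[
\Lambda^*=\{\xi\in\C^n\mid\langle\xi,\Lambda\rangle\subset\Z\}
\]
is the dual lattice. We denote by $B_r$ the image in $T$ of the closed ball of radius $r$ about the origin.

\subsection{Oka complements}

\begin{theorem}\label{theorem torus}
Let $K$ be a polynomially convex compact subset of an open fundamental parallelepiped $\Pi$ of $\Lambda$. Then $T\setminus K$ is Oka.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_{2n}$ be the real affine coordinates in which $\Pi$ is the open unit cube. Then $\Lambda$ acts by the integral translations. Each $x_i$ is the real part of a complex affine function $\ell_i$. As $K$ is compact, there is $0<\delta<1/2$ with $\delta\leq x_i\leq1-\delta$ on $K$ for all $i$. So $E=K+\Lambda$ misses $W(\delta)$, and each $E_k$ is a translate of $K$. By Theorem \ref{theorem walls}, $\C^n\setminus E$ is Oka. It is an unramified covering of $T\setminus K$, and we conclude by Theorem \ref{theorem known}\eqref{item cover}.
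\end{proof}

\begin{corollary}\label{corollary radius}
If $\Lambda^*$ has a basis of vectors of length less than $1/(2r)$, then $T\setminus B_r$ is Oka. This is the case if $0<r<\lambda/(4n^2)$, where $\lambda$ is the length of a shortest nonzero vector of $\Lambda$.
\end{corollary}

\begin{proof}
If $\xi_1,\dots,\xi_{2n}$ is such a basis, the closed ball of radius $r$ lies in the open fundamental parallelepiped $\{z\mid|\langle\xi_i,z\rangle|<1/2\text{ for all }i\}$. Compact convex sets are polynomially convex, so Theorem \ref{theorem torus} applies.

For the second claim, let $\mu$ be the last successive minimum of $\Lambda^*$. Banaszczyk's transference theorem \cite[Theorem 2.1]{Ban} gives $\lambda\mu\leq2n$. By Mahler's lemma \cite[Chapter V, Lemma 8]{Cas}, the lattice $\Lambda^*$ of rank $2n$ has a basis of vectors of length at most $n\mu\leq2n^2/\lambda$.
\end{proof}

For the application to K3 surfaces we need to remove several sets at once. By a \emph{closed coordinate ball} about a point $p$ we mean a set $\{|u|\leq r\}$, where $u$ is a system of holomorphic coordinates centered at $p$. We allow $r=0$. When we speak of sufficiently small coordinate balls, the coordinates are arbitrary but are fixed before $r$ is chosen.

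\begin{corollary}\label{corollary several}
Let $p_1,\dots,p_s\in T$ be distinct points. The complement of a union of sufficiently small closed coordinate balls about the $p_j$ is Oka.
\end{corollary}

\begin{proof}
A general translate $\Pi$ of an open fundamental parallelepiped contains a lift of each $p_j$. Choose a complex linear form $\ell$ which takes distinct values at these lifts. The image of a sufficiently small ball under a fixed local biholomorphism at its center is convex. So for small radii, the coordinate balls lift to compact convex sets $K_j\subset\Pi$ whose images $\ell(K_j)$ lie in pairwise disjoint closed discs. By induction using Lemma \ref{lemma kallin}, $\bigcup_jK_j$ is polynomially convex. Now apply Theorem \ref{theorem torus}.
\end{proof}

\begin{remark}
By Theorem \ref{theorem known}\eqref{item cover}, Corollary \ref{corollary several} also holds for every manifold with a finite unramified covering by $T$. This includes all compact flat K\"ahler manifolds of dimension at least two, for instance bielliptic surfaces.
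\end{remark}

\subsection{A sharp threshold}
Let
\[
\Lambda=D_4=\{x\in\Z^4\mid x_1+x_2+x_3+x_4\text{ is even}\}\subset\R^4.
\]
Its shortest nonzero vectors have length $\sqrt2$, so $B_r$ is embedded for $r<1/\sqrt2$. The orthogonal complex structures on $\R^4$ form two $2$-spheres, and a given real plane is a complex line for only finitely many of them. Hence for all but countably many of these structures, no complex line through the origin is spanned over $\R$ by vectors of $\Lambda$. We fix a structure with this property and let $T$ be the resulting torus.

\begin{theorem}\label{theorem sharp}
For this torus, $T\setminus B_r$ is Oka if $0<r<1/2$ and Kobayashi hyperbolic if $1/2<r<1/\sqrt2$.
\end{theorem}

\begin{proof}
The dual lattice is $\Lambda^*=\Z^4\cup(\Z+\frac12)^4$. It has the basis of unit vectors
\[
(1,0,0,0),\quad(0,1,0,0),\quad(0,0,1,0),\quad\tfrac12(1,1,1,1),
\]
so the first claim follows from Corollary \ref{corollary radius}.

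For the second we use Brody's method \cite{Br} as Green did for tori \cite{Gr}. Suppose $T\setminus B_r$ is not hyperbolic. Then the derivatives at the origin of holomorphic maps from the unit disc to $T\setminus B_r$ are unbounded in the flat metric, since otherwise the Kobayashi--Royden pseudometric would dominate a positive multiple of that metric. Brody's reparametrization lemma yields a nonconstant holomorphic map $f:\C\to T$ with bounded derivative whose image misses the interior of $B_r$. By Liouville's theorem, a lift of $f$ to $\C^2$ is affine.

The closure of $f(\C)$ is therefore a coset of a real subtorus whose tangent space contains a complex line. By the choice of complex structure, this subtorus has dimension at least three. So the closure contains a set of the form
\[
\{z\in T\mid\langle\xi,z\rangle\equiv a \bmod \Z\}
\]
with $\xi\in\Lambda^*$ primitive and $|a|\leq1/2$. This set contains the image of $a\xi/|\xi|^2$. Every nonzero vector of $\Lambda^*$ has length at least one, so this point is at distance at most $1/2<r$ from the origin. It lies in the interior of $B_r$, a contradiction.
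\end{proof}

\begin{remark}
Neither argument decides the case $r=1/2$. For a general lattice we do not determine the exact range of radii for which the complement is Oka.
\end{remark}

\section{Applications to K3 surfaces}\label{sec K3}

For a two-dimensional complex torus $A$, we write $A[2]$ for its $2$-torsion subgroup and $\Km(A)$ for the minimal resolution of $A/\{\pm1\}$.

\subsection{Kummer configurations}
A \emph{Kummer configuration} on a K3 surface $X$ is a union $D$ of sixteen pairwise disjoint smooth rational curves. By a theorem of Nikulin \cite{Ni}, there are then a torus $A$ and an isomorphism $X\cong\Km(A)$ under which $D$ is the exceptional locus. In particular, there is an unramified double covering
\begin{equation}\label{eq cover}
A\setminus A[2]\longrightarrow X\setminus D.
\end{equation}

\begin{proposition}\label{proposition cover}
Let $D_1,\dots,D_t$ be Kummer configurations on a K3 surface $X$ with $D_1\cap\dots\cap D_t=\emptyset$, and let $p_1,\dots,p_s$ be distinct points outside $D_1\cup\dots\cup D_t$. If $B$ is a union of sufficiently small closed coordinate balls about the $p_j$, then $X\setminus B$ is Oka.
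\end{proposition}

\begin{proof}
We may assume that $B$ misses every $D_i$. Let $A_i$ be the torus associated with $D_i$, and let $B_i'$ be the preimage of $B$ under \eqref{eq cover}. It is a union of $2s$ small coordinate balls. By Corollary \ref{corollary several}, applied with radius zero at the points of $A_i[2]$, the manifold $A_i\setminus(A_i[2]\cup B_i')$ is Oka if the radii are small enough. Hence so is $X\setminus(D_i\cup B)$, by Theorem \ref{theorem known}\eqref{item cover}. As there are finitely many $i$, we can achieve this for all of them at once. These sets are Zariski open in $X\setminus B$ and cover it, so Theorem \ref{theorem known}\eqref{item local} finishes the proof.
\end{proof}

\begin{lemma}\label{lemma three}
Let $A$ be the Jacobian of a smooth curve of genus two, and assume that $A$ is isogenous to $F\times F$ for an elliptic curve $F$. Then $X=\Km(A)$ has three Kummer configurations with no common point.
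\end{lemma}

\begin{proof}
Let $D_1=\bigcup_{a\in A[2]}N_a$ be the exceptional locus. Each $N_a$ is naturally identified with $\P^1=\P(T_0A)$.

Let $\Theta\subset A$ be a symmetric theta divisor. It is a smooth genus two curve on which $-1$ acts as the hyperelliptic involution. Any two of its sixteen translates by $A[2]$ meet in exactly two points, transversally, and these points are $2$-torsion. This is the classical $16_6$ configuration, see \cite[\S 10.2]{BiL}. The strict transforms of the images of these translates are thus sixteen disjoint smooth rational curves on $X$. Let $D_2$ be their union. As $D_1\cap D_2$ is finite, so is
\[
S=\bigcup_{a\in A[2]}(N_a\cap D_2)\subset\P^1.
\]

Write $F=\C/\Gamma_F$ and $A=\C^2/\Gamma$, where $\Gamma$ is commensurable with $\Gamma_F\oplus\Gamma_F$. Choose $y\in\P^1(\Q)\setminus S$ and a nonzero nilpotent integral $2\times2$ matrix $\nu$ with kernel $y$. Since $\nu$ maps $\Gamma_F\oplus\Gamma_F$ to itself, there is an integer $m>0$ with $m\nu(\Gamma)\subset2\Gamma$. Then $u=1+m\nu$ is an automorphism of $A$, with inverse $1-m\nu$, and it fixes $A[2]$ pointwise. The induced automorphism of $X$ preserves each $N_a$ and acts on it as $u$ acts on $\P^1$.

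For every $w\in\P^1$ we have $u^k(w)\to y$ as $k\to\infty$. Since $y\notin S$, it follows that $u^k(S)\cap S=\emptyset$ for large $k$. The Kummer configuration $D_3=u^k(D_2)$ then satisfies $D_1\cap D_2\cap D_3=\emptyset$.
\end{proof}

Combining Proposition \ref{proposition cover} and Lemma \ref{lemma three}, we obtain:

\begin{theorem}\label{theorem K3}
Let $X$ be as in Lemma \ref{lemma three}. There is a finite union of curves $Z\subset X$ such that the complement of a union of sufficiently small closed coordinate balls about finitely many given points of $X\setminus Z$ is Oka.\qed
\end{theorem}

\subsection{Density of the periods}
Let $\Lambda_{K3}$ be the K3 lattice. We view the period domain $\Omega$ as the space of oriented positive definite planes in $\Lambda_{K3}\otimes\R$. We use the following case of Verbitsky's classification of orbit closures \cite{V15,V17}, in the form stated by Bakker--Lehn \cite[\S 3]{BL}. It is a consequence of Ratner's theorem, and it is also the source of density in \cite{XZ}.

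\begin{theorem}[Verbitsky]\label{theorem verbitsky}
If a plane $P\in\Omega$ contains no nonzero vector of $\Lambda_{K3}$, then its orbit under $\mathrm{O}(\Lambda_{K3})$ is dense in $\Omega$.
\end{theorem}

\begin{proposition}\label{proposition dense}
The set $\mathcal S\subset\Omega$ of periods of marked K3 surfaces as in Lemma \ref{lemma three} is dense.
\end{proposition}

\begin{proof}
The Siegel upper half space $\mathfrak H_2$ parametrizes principally polarized abelian surfaces, and the Jacobians form a dense open subset. The $\mathrm{Sp}_4(\Q)$-orbit of the square of an elliptic curve is dense in $\mathfrak H_2$ and consists of surfaces isogenous to that square. So the abelian surfaces of Lemma \ref{lemma three} are dense in $\mathfrak H_2$.

As $\mathfrak H_2$ is contractible, the associated family of Kummer surfaces can be marked. The primitive second cohomology of the abelian surfaces gives a rational subspace $V\subset\Lambda_{K3}\otimes\Q$ of signature $(2,3)$. By the local Torelli theorem for abelian surfaces, the image of the period map is open in the space $\Omega_V$ of oriented positive planes in $V\otimes\R$. Thus the closure $\overline{\mathcal S}$ contains a nonempty open subset of $\Omega_V$.

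The planes containing a given nonzero vector form a closed nowhere dense subset of $\Omega_V$. By Baire's theorem, $\overline{\mathcal S}$ contains a plane with no nonzero lattice vector. Since $\overline{\mathcal S}$ is invariant under $\mathrm{O}(\Lambda_{K3})$, Theorem \ref{theorem verbitsky} gives $\overline{\mathcal S}=\Omega$.
\end{proof}

This completes the proof of Theorem \ref{intro K3}. The admissible radius in Theorem \ref{theorem K3} depends on the surface, and we have no lower bound that would allow us to pass to a limit in moduli. We therefore leave the following open.

\begin{question}\label{question K3}
Does every K3 surface contain a closed coordinate ball of positive radius whose complement is Oka?
\end{question}

\end{document}
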